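# Cercignani's conjecture: the sharp range of validity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a Boltzmann kernel that grows like $|v-v_*|^\gamma$ and has an angular singularity of order $\nu$. We prove that, on densities with bounded entropy and a bounded exponential moment of order $\kappa\in[0,2]$, the entropy production controls the relative entropy linearly if and only if
$$2\gamma\ge(2-\nu)(2-\kappa).$$
The case $\kappa=0$ is Villani's conjecture that the strong form of Cercignani's conjecture holds exactly when $\gamma+\nu\ge2$. The case $\gamma=\kappa=1$, $\nu=0$ gives Cercignani's inequality at positive times along the homogeneous hard-sphere flow, for all data with finite mass, energy and entropy. For the inhomogeneous non-cutoff equation under hydrodynamic bounds, we prove propagation of Gaussian upper bounds and appearance of exponential ones. This answers a question of Imbert, Mouhot and Silvestre and supplies the required moments in that setting.

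## 1. Introduction

Let $d\ge2$. For $v,v_*\in\mathbb R^d$ and $\sigma\in\mathbb S^{d-1}$, put
$$u=v-v_*,\qquad v'=\frac{v+v_*+|u|\sigma}2,\qquad v'_*=\frac{v+v_*-|u|\sigma}2,\qquad \cos\theta=\frac{u\cdot\sigma}{|u|}.$$
We use the usual abbreviations $f_*,f',f'_*$, and write $F=ff_*$ and $F'=f'f'_*$. The entropy production for a kernel $B(|u|,\theta)\ge0$ is
$$D(f)=\frac14\iiint B\,(F-F')\log\frac F{F'}\,d\sigma\,dv_*\,dv\in[0,\infty].$$
Since $F'$ is even in $\sigma$, we replace $B$ by $[B(\theta)+B(\pi-\theta)]\mathbf 1_{\theta\le\pi/2}$. The model kernels are $|u|^\gamma\beta_\nu(\theta)$, where
$$\beta_0=1,\qquad \beta_\nu(\theta)=\theta^{-(d-1)-\nu}\quad(0<\nu<2).$$
Hard spheres correspond to $\gamma=1$, $\nu=0$. By convention, $\nu=2$ denotes the Landau entropy production
$$D(f)=2\iint|u|^{\gamma+2}\,\big|\Pi(\nabla_v-\nabla_{v_*})\sqrt F\big|^2\,dv_*\,dv,$$
where $\Pi$ is the projection onto $u^\perp$.

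Call $f\ge0$ *normalized* if $\int(1,v,|v|^2)f=(1,0,d)$. Let $M=(2\pi)^{-d/2}e^{-|v|^2/2}$ and $H(f)=\int f\log(f/M)$. In 1982 Cercignani [C] conjectured that
$$D(f)\ge\lambda H(f).\tag{1}$$
The *strong form* of the conjecture asks that $\lambda>0$ depend only on the kernel and on an upper bound for $H(f)$.

### Previous results

* For cutoff kernels with $0\le\gamma<2$, (1) is false (Bobylev [Bo], Wennberg [W], Bobylev–Cercignani [BC]). It fails even under bounds on all polynomial moments and Sobolev norms, together with a Gaussian lower bound.
* Villani [V2] proved the strong form when $B\ge K(1+|u|^2)$. Desvillettes and Villani [DV] proved it for the Landau operator with $\gamma=0$.
* For physical Boltzmann kernels, the work of Carlen–Carvalho [CC] and Toscani–Villani [TV] led to Villani's inequality $D\ge\lambda_\varepsilon H^{1+\varepsilon}$ [V2]. It requires smoothness, moments and a lower bound. The recent version of Lee [L] requires only pointwise upper and lower bounds, and its exponent is also greater than $1$.

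The counterexamples leave open non-cutoff kernels and exponentially decaying densities [V1, DMV]. Villani conjectured that, for $\gamma>-d$ and $\nu\in[0,2]$, the strong form holds if and only if $\gamma+\nu\ge2$ [DMV, Conjecture 1].

The survey [DMV] also asks whether (1) holds along solutions, and records no result on this "strong semigroup conjecture". Exponential relaxation for hard spheres is known, by linearization and spectral theory [M].

### New results

**Theorem 1.** *Let $0\le\nu<2$ and $0\le\kappa\le2$, and assume*
$$2\gamma\ge(2-\nu)(2-\kappa).\tag{2}$$
*Suppose $B\ge K|u|^\gamma\beta_\nu(\theta)$ for $0<\theta\le\pi/2$, with $K>0$. Given $H_0,a,A>0$, there is $\lambda=\lambda(d,\gamma,\nu,\kappa,K,H_0,a,A)>0$ such that (1) holds for every normalized $f$ with*
$$H(f)\le H_0,\qquad \int fe^{a|v|^\kappa}\,dv\le A.$$
*When $\kappa=0$, the second hypothesis is omitted.*

No smoothness or lower bound on $f$ is assumed, and $\lambda$ can be computed from the proof. Condition (2) is sharp.

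**Theorem 2.** *Let $\gamma>-d$ and $\nu,\kappa\in[0,2]$, and suppose (2) fails. If $\nu<2$, assume $B\le|u|^\gamma b(\theta)$, where $b$ is integrable on the sphere if $\nu=0$ and $b\le K\beta_\nu$ if $\nu>0$. Let $a>0$, with $a<1/2$ if $\kappa=2$. Then there are normalized $f_n$ such that*
$$ce^{-|v|^2}\le f_n\le C_j\langle v\rangle^{-j}\ \text{ for all } j,\qquad \sup_n\int f_ne^{a|v|^\kappa}<\infty,$$
*while $H(f_n)\to0$ and $D(f_n)/H(f_n)\to0$.*

**Corollary 3 (Villani's conjecture).** *Let $\gamma>-d$. For $B\asymp|u|^\gamma\beta_\nu$ with $0\le\nu<2$, and for the Landau case $\nu=2$, the strong form of Cercignani's conjecture holds if and only if $\gamma+\nu\ge2$.*

**Corollary 4 (hard spheres).** *Let $f_t$ be the energy-conserving solution of the spatially homogeneous equation with $B=|u|$. Assume $f_0$ is normalized and $H(f_0)\le H_0$. For each $t_0>0$ there is $\lambda(d,H_0,t_0)>0$ such that*
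$$D(f_t)\ge\lambda H(f_t)\quad\text{and}\quad H(f_t)\le H_0e^{-\lambda(t-t_0)}\qquad(t\ge t_0).$$

Our last result concerns
$$\partial_tf+v\cdot\nabla_xf=Q(f,f):=\iint B\,(F'-F)\,d\sigma\,dv_*\quad\text{on }[0,T]\times\mathbb T^d\times\mathbb R^d.$$
We work in the setting of [IMS2]:

* $\gamma\in(-2,2)$, $\nu\in(0,2)$ and $0\le\gamma+\nu\le2$.
* Before symmetrization, $B$ is $|u|^\gamma\sin^{1-d-\nu}(\theta/2)\cos^{\gamma+\nu+1}(\theta/2)$ times a smooth positive function of $\cos\theta\in[-1,1]$.
* $f\ge0$ is a continuous classical solution, differentiable in $(t,x)$ and twice differentiable in $v$. Each $\langle v\rangle^jf$ is bounded, which is used only qualitatively.
* At every $(t,x)$, we have $0<m_0\le\int f\,dv\le M_0$, $\int|v|^2f\,dv\le E_0$ and $\int f\log f\,dv\le H_0$.

**Theorem 5.** *In this setting the following hold, with $N,a>0$ depending only on $d$, the kernel, the hydrodynamic bounds and the constants named.*

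*(a) If $f(0,x,v)\le C_0e^{-a_0|v|^2}$ with $a_0>0$, then $f\le Ne^{-a|v|^2}$ for all $t\in[0,T]$.*

*(b) If $\gamma>0$ and $t_0>0$, then $f\le N\exp(-a|v|^{2\gamma/(2-\nu)})$ for $t\in[t_0,T]$.*

*Suppose moreover that $\gamma\ge0$ in case (a), or $2\gamma+\nu\ge2$ in case (b). Then at these times (1) holds for $f(t,x,\cdot)$, uniformly in $(t,x)$, with $H$ the entropy relative to the local Maxwellian.*

The paper [IMS2] proves polynomial upper bounds, and lists exponential and Gaussian bounds as its first open question. Gaussian bounds were known for the homogeneous cutoff equation [GPV], in integral form for homogeneous non-cutoff hard potentials [Fo], and for the Landau equation [CSS]. The exponent in (b) is the one Fournier [Fo] found for homogeneous moments.

### Method

The proof of Theorem 1 resembles the scheme by which Imbert, Mouhot and Silvestre [IMS1] prove Gaussian lower bounds, which builds on Carleman's spreading argument. One first controls $f$ on a core. One then compares $f$ with a barrier, and uses the sign of the collision integrand to discard all collisions except a chosen family that links a fast velocity to the controlled region.

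Here we work with the integrand of $D$. The core estimate is a bound in Hellinger distance (Section 3), and the barrier is a multiple of the best-fitting Maxwellian. In the chosen collisions, a particle of speed $|v|$ gives a core particle a speed of order at least $|v|^{\kappa/2}$. Their rate is $|v|^{\gamma+\nu-\kappa\nu/2}$, and each can produce entropy of order $|v|^\kappa$. Condition (2) says that the product dominates $|v|^2$.

Theorem 5 uses the scheme in its original form, at a first contact point.

## 2. Preliminaries

In Sections 2–6 we assume the hypotheses of Theorem 1, and $C,c>0$ depend only on its parameters. Note that (2) implies $\gamma\ge0$. Norms are $L^2$ norms, and $\operatorname{av}_\sigma$ is the average over the sphere.

The pre-post collisional map $(v,v_*,\sigma)\mapsto(v',v'_*,u/|u|)$ is a measure-preserving involution that preserves $|u|$ and $\theta$.

Let $g=\sqrt f$ and
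$$\mathcal E=\iiint_{\theta\le\pi/2}|u|^\gamma\beta_\nu(\theta)\,(\sqrt F-\sqrt{F'})^2.$$
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, we have $\mathcal E\le D(f)/K$.

Put $\mathsf e(x,y)=x\log(x/y)-x+y\ge0$. By convex duality,
$$(x-y)\log(x/y)\ge\mathsf e(x,y)\ge\varphi x-e^\varphi y\qquad(\varphi\in\mathbb R).\tag{3}$$

We have $H(f)=\int\mathsf e(f,M)$, and $\mathsf e(f,M)\ge\frac12f\log f$ where $f\ge e^2$. Hence, for $t\ge e^2$ and measurable $S$,
$$\int_{f>t}f\le\frac{2H_0}{\log t},\qquad \int_Sf\le t|S|+\frac{2H_0}{\log t}.\tag{4}$$
Finally, set $\rho=\sqrt{2d}$. Chebyshev's inequality gives $\int_{B_\rho}f\ge1/2$.

## 3. The core estimate

### The best-fitting Maxwellian

Consider $\langle g,m\rangle$ as $m$ ranges over square roots of unit-mass Maxwellians,
$$m=(2\pi\Theta)^{-d/4}e^{-|v-\bar v|^2/(4\Theta)}.$$
Jensen's inequality gives $\langle g,\sqrt M\rangle\ge\alpha_0:=e^{-H_0/2}$.

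By (4) and the energy bound, choose $t,r$ so that $f$ has mass at most $\alpha_0^2/4$ on $\{f>t\}\cup B_r^c$. If $\langle g,m\rangle\ge\alpha_0$, then $\sqrt t\int_{B_r}m\ge\alpha_0/2$. Since $\int m=C\Theta^{d/4}$ and $\sup m=C\Theta^{-d/4}$, this bounds $\Theta$ above and below, and then it bounds $|\bar v|$.

Therefore the maximum $\alpha\ge\alpha_0$ of $\langle g,m\rangle$ is attained. Fix a maximizer $m$, and put
$$\mathcal M=m^2,\qquad k=g-m.$$
The bounds on $\Theta$ and $\bar v$ give a constant $c_1>0$ with
$$e^{-C\langle v\rangle^2}\le\mathcal M\le Ce^{-c_1|v|^2}.\tag{5}$$
Also $mm_*=m'm'_*$.

**Lemma 6.** $\displaystyle\ \|k\|^2\le64\alpha^{-4}\iint\operatorname{av}_\sigma(\sqrt F-\sqrt{F'})^2.$

*Proof.* The statement is invariant under translations and $L^2$-normalized dilations. The proof uses only $\|g\|=1$ and the maximality of $m$, so we may assume $m=\sqrt M$.

Let $h=g-\alpha m$. Then $\|h\|^2=1-\alpha^2$. Maximality in $\bar v$ and $\Theta$ gives
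$$h\perp m,\ v_1m,\dots,v_dm,\ |v|^2m.\tag{6}$$

On $L^2(\mathbb R^{2d})$, let $P\Psi=\operatorname{av}_\sigma\Psi(v',v'_*)$. This is the orthogonal projection obtained by averaging over the orthogonal maps that fix $v+v_*$ and rotate $u$. With $\delta=\|(I-P)(g\otimes g)\|$, the integral in the statement equals $2\delta^2$.

*Step 1: the linear gap.* Every $h$ satisfying (6) obeys
$$\|(I-P)(h\otimes m+m\otimes h)\|^2=2\|h\|^2-4\|P(h\otimes m)\|^2\ge\tfrac12\|h\|^2.\tag{7}$$
To check the inequality, we use the classical diagonalization for Maxwell molecules [Bo]. The form $\|P(h\otimes m)\|^2$ is diagonal on Hermite functions of degree $n$ and angular degree $l$, where $l\le n$ and $n-l$ is even. Its eigenvalues are
$$\operatorname{av}_\sigma\big[z^nP_l(z)\big],\qquad z=\cos(\theta/2),$$
where $P_l$ is the Gegenbauer polynomial of $\mathbb S^{d-1}$ with $P_l(1)=1$.

Condition (6) removes $(n,l)=(0,0),(1,1),(2,0)$. On $[0,1]$ we have $|P_l|\le1$ and
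$$P_1=z,\qquad P_2=\frac{dz^2-1}{d-1}\le z^2,\qquad P_3=z\,\frac{(d+2)z^2-3}{d-1}\le z.$$
So every remaining eigenvalue is at most $\operatorname{av}_\sigma z^4=(1+1/d)/4\le3/8$. This proves (7).

*Step 2: a continuity argument.* For $0\le r\le1$, let $T_r$ multiply Hermite functions of degree $n$ by $r^n$. The contraction $T_r\otimes T_r$ is a function of the harmonic oscillator on $\mathbb R^{2d}$. It therefore commutes with orthogonal maps, and hence with $P$.

The function $h_r=T_rh$ satisfies (6), and
$$T_rg\otimes T_rg=\alpha^2m\otimes m+\alpha(h_r\otimes m+m\otimes h_r)+h_r\otimes h_r.$$
Apply $I-P$, which annihilates $m\otimes m$. With $y(r)=\|h_r\|$ and $b=\alpha/\sqrt2$, (7) gives
$$b\,y(r)\le\delta+y(r)^2\qquad(0\le r\le1).$$
The function $y$ is continuous, with $y(0)=0$ and $y(1)\le1$.

If $y(1)\le b/2$, then $y(1)\le2\delta/b$. Otherwise $y(r)=b/2$ for some $r$, so $\delta\ge b^2/4$ and $y(1)\le1\le4\delta/b^2$. In both cases $\|h\|\le8\delta/\alpha^2$. Finally,
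$$\|k\|^2=2(1-\alpha)\le2\|h\|^2\le128\,\delta^2/\alpha^4.\qquad\square$$

Optimizing to remove the zero modes is the device of Bianchi and Egnell [BE]. Passing from local to global stability along a flow is in the spirit of [DEFFL]. The commutation of collisions with Gaussian semigroups was exploited in [CC, TV].

**Proposition 7.** $\ \|k\|^2\le C\mathcal E$.

*Proof.* Split the integral in Lemma 6 at $|u|=r$. Since $F'$ is even in $\sigma$, the region $|u|\ge r$ contributes at most $Cr^{-\gamma}\mathcal E$.

On $|u|<r$, subtract $mm_*=m'm'_*$ from both $\sqrt F$ and $\sqrt{F'}$, and use
$$\sqrt F-mm_*=kg_*+mk_*.\tag{8}$$
By the pre-post change of variables, this region contributes at most
$$4\iint_{|u|<r}(kg_*+mk_*)^2\le8\|k\|^2\sup_v\int_{B_r(v)}(f+\mathcal M).$$
By (4) and (5), the supremum tends to $0$ with $r$, uniformly in $f$. Fix $r$ small enough to absorb this term. $\square$

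## 4. Large values of $f$

**Proposition 8.** *There is a constant $K_1\ge e$ such that $\int_{f>K_1}f\log f\le CD(f)$. If $\nu>0$, the right side can be replaced by $C\mathcal E$.*

*Proof.* Let $c_0=1/(4|B_\rho|)$ and $S=B_\rho\cap\{f\ge c_0\}$. Then $\int_Sf\ge1/4$, so (4) gives $|S|\ge s_0>0$. Choose $r$ with $|B_r|=s_0/2$.

Fix $v$ and $\theta_0\in(0,1]$. The set
$$\Omega=\{(v_*,\sigma):v_*\in S\setminus B_r(v),\ \theta_0/2\le\theta\le\theta_0\}$$
has measure at least $c\theta_0^{d-1}$.

For fixed $\sigma$, the maps $v_*\mapsto v'$ and $v_*\mapsto v'_*$ are injective on $\{0<\theta<\pi\}$. Indeed, $y=u\mp|u|\sigma$ determines $|u|=\mp|y|^2/(2y\cdot\sigma)$. Their Jacobians are $2^{-d}(1\mp\cos\theta)$, and both are at least $c\theta_0^2$ on $\Omega$.

Since $|\{f>t\}|\le1/t$, the part of $\Omega$ where $f'>t$ or $f'_*>t$ has measure at most $C\theta_0^{-2}/t$. Take $t$ to be a large multiple of $\theta_0^{-d-1}$. Then on a subset of $\Omega$ of measure at least $c\theta_0^{d-1}$,
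$$|u|\ge r,\qquad F\ge c_0f(v),\qquad F'\le C\theta_0^{-2(d+1)}.$$

Now let $f(v)>K_1$, with $K_1$ large.

If $\nu=0$, take $\theta_0=1$. On this subset, $B(F-F')\log(F/F')\ge cf(v)\log f(v)$.

If $\nu>0$, take $\theta_0=f(v)^{-1/(4d+4)}$. Then $F'\le C\sqrt{f(v)}$, so $(\sqrt F-\sqrt{F'})^2\ge cf(v)$. The integral in $(v_*,\sigma)$ defining $\mathcal E$ is then at least $cf(v)\theta_0^{-\nu}\ge cf(v)\log f(v)$.

In either case, integrate over $\{f>K_1\}$. $\square$

## 5. Spreading the estimate to large velocities

Write $\ell=\log(f/\mathcal M)$.

**Proposition 9.** *There is a constant $\Lambda\ge4$ such that the set $U=\{f>\Lambda\mathcal M\}$ satisfies*
$$\int_Uf\min(\ell,|v|^2)\le CD(f).$$
*If $\kappa=0$, the right side can be replaced by $C\mathcal E$.*

We will use the elementary bound
$$\tilde f:=f\,\mathbf 1_{f>4\mathcal M}\le4k^2,\qquad\text{so that}\qquad\int\tilde f\le C\mathcal E.\tag{9}$$

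### The chosen collisions

Set $N=1$ if $\kappa>0$. If $\kappa=0$, a constant $N\ge10\rho$ will be chosen below. Take $R\ge1$ so large that
$$10\rho\le N|v|^{\kappa/2}\le|v|\qquad\text{for }|v|\ge R.$$
For $v\ne0$, define
$$\theta_v=1\quad(\nu=0),\qquad \theta_v=N|v|^{\kappa/2-1}\quad(\nu>0).$$
For $|v|\ge R$, let $p_v$ be the uniform probability density on $\{\sigma:\theta_v/2\le\theta\le\theta_v\}$. Put
$$d\mu=\mathbf 1_{|v|\ge R}\,\mathbf 1_{|v_*|\le\rho}\,p_v\,d\sigma\,dv_*\,dv.$$

**Lemma 10.** *On the support of $\mu$,*
$$|u|^\gamma\beta_\nu(\theta)\ge cN^{-\nu}|v|^{2-\kappa}p_v,\tag{10}$$
$$|v|/3\le|v'|\le2|v|,\qquad |v'_*|\ge N|v|^{\kappa/2}/10.\tag{11}$$
*Moreover, there is $C_d$ depending only on $d$ such that, for every $\Psi\ge0$,*
$$\int\Psi(v',v'_*)\,d\mu\le C_d\iint\Psi(w,w_*)\,dw\,dw_*.\tag{12}$$

*Proof.* On the support, $0.9|v|\le|u|\le1.1|v|$ and $p_v\asymp\theta_v^{1-d}$. Hence
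$$|u|^\gamma\beta_\nu\ge c|v|^\gamma\theta_v^{-\nu}p_v=cN^{-\nu}|v|^{\gamma+\nu-\kappa\nu/2}p_v.$$
Condition (2) is exactly $\gamma+\nu-\kappa\nu/2\ge2-\kappa$. This proves (10).

Next, $|v'-v|=|v'_*-v_*|=|u|\sin(\theta/2)$ lies between $\theta_v|v|/5$ and $0.55|v|$. Since $\theta_v|v|\ge N|v|^{\kappa/2}\ge10\rho$, (11) follows.

By (11), $\theta_v/\theta_{v'}\in[1/3,2]$. So the density of $\mu$ is at most a dimensional constant times $\theta_{v'}^{1-d}\mathbf 1_{\theta\le2\theta_{v'}}$. Apply the pre-post change of variables and integrate in $\sigma$ to obtain (12). $\square$

### Proof of Proposition 9 when $\kappa=0$

Let $X=\int|v|^2k^2$, which is finite. Subtracting the primed version of (8) from (8) gives
$$kg_*=(\sqrt F-\sqrt{F'})-mk_*+m'k'_*+k'g'_*.$$
Square this identity, multiply by $|v|^2$, and integrate against $\mu$. The left side is at least $\frac12\int_{|v|\ge R}|v|^2k^2$. By Lemma 10 and (5),
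$$\int|v|^2(\sqrt F-\sqrt{F'})^2\,d\mu\le CN^\nu\mathcal E,\qquad \int|v|^2\big[(mk_*)^2+(m'k'_*)^2\big]\,d\mu\le C\|k\|^2,$$
and
$$\int|v|^2(k'g'_*)^2\,d\mu\le9C_dX\int_{|w|\ge N/10}f\le\frac{900\,d\,C_d}{N^2}\,X.$$
Consequently
$$X\le CN^\nu\mathcal E+(C+R^2)\|k\|^2+7200\,d\,C_dN^{-2}X.$$
Fix $N$ so that the last coefficient is at most $1/2$, and take $R=N$. Proposition 7 gives $X\le C\mathcal E$. With $\Lambda=4$, (9) gives $\int_Uf|v|^2\le4X\le C\mathcal E$. $\square$

### Proof of Proposition 9 when $\kappa>0$

Let $\eta=\min(1,a/18,c_1/400)$ and $\Lambda=e^{64/\eta}$. Enlarge $R$ so that $\eta R^\kappa\ge64$. On $U_R=U\cap\{|v|\ge R\}$, define
$$\varphi=\eta\min(\ell,|v|^\kappa).$$
Then $\varphi\ge64$ and $e^\varphi\mathcal M\le f$ on $U_R$. The quantity
$$J=\int_{U_R}f\,|v|^{2-\kappa}\varphi$$
is at most $d$, so it is finite.

Keep only the chosen collisions with $v\in U_R$. By (10), (3) and $\int_{B_\rho}f\ge1/2$,
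$$\frac J2\le CD(f)+\int\mathbf 1_{U_R}(v)\,|v|^{2-\kappa}e^{\varphi(v)}F'\,d\mu.\tag{13}$$
Since $f\le4\mathcal M+\tilde f$ and $\mathcal M'\mathcal M'_*=\mathcal M\mathcal M_*$,
$$F'\le16\mathcal M\mathcal M_*+4\tilde f'\mathcal M'_*+f'\tilde f'_*.$$

The first term contributes at most $16\int_{U_R}f|v|^{2-\kappa}\le J/4$ to (13).

For the other two terms, use $|v|^{2-\kappa}e^\varphi\le Ce^{2\eta|v|^\kappa}$. By (11), we have both $|v|^\kappa\le100|v'_*|^2$ and $|v|^\kappa\le9|v'|^\kappa$. By (12), these two terms contribute at most
$$C\Big(\int\tilde f\Big)\Big(\int\mathcal Me^{200\eta|w|^2}\,dw+\int fe^{18\eta|w|^\kappa}\,dw\Big)\le C\mathcal E.$$
Here we used (5), (9) and the exponential moment.

Thus $J\le CD(f)$. Since $|v|^{2-\kappa}\ge1$ on $U_R$, we have $J\ge\eta\int_{U_R}f\min(\ell,|v|^2)$. The rest of $U$ contributes at most $R^2\int\tilde f\le C\mathcal E$. $\square$

## 6. Proof of Theorem 1 and the corollaries

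**Proof of Theorem 1.** The function $\log(M/\mathcal M)$ is a linear combination of $1$, $v$ and $|v|^2$. Hence $\int f\log(M/\mathcal M)=\int M\log(M/\mathcal M)\ge0$, and so
$$H(f)\le\int\mathsf e(f,\mathcal M).$$

Outside $U$,
$$\mathsf e(f,\mathcal M)\le(f-\mathcal M)^2/\mathcal M\le(1+\sqrt\Lambda)^2k^2.$$
On $U$ we have $\mathsf e(f,\mathcal M)\le f\ell$. By (5), $\ell\le\log_+f+C\langle v\rangle^2$, and therefore
$$\ell\le\log_+f+C+C\min(\ell,|v|^2)\quad\text{on }U.$$
Using (9), we obtain
$$H(f)\le C\|k\|^2+\int_{f>K_1}f\log f+C\int_Uf\min(\ell,|v|^2).$$
Propositions 7, 8 and 9 bound the three terms by $CD(f)$. $\square$

When $\nu>0$ and $\kappa=0$, those propositions give the stronger inequality
$$H(f)\le C\mathcal E\qquad(0<\nu<2,\ \gamma+\nu\ge2).\tag{14}$$

**Proof of Corollary 3.** Necessity is Theorem 2 with $\kappa=0$. Sufficiency for $\nu<2$ is Theorem 1 with $\kappa=0$. For the Landau operator with $\gamma=0$, the strong form is the theorem of [DV].

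It remains to treat the Landau operator with $\gamma>0$. Write $u=|u|\omega$. Then
$$D(f)=8\iint|u|^\gamma|\nabla_\omega\sqrt F|^2,$$
where the spherical gradient is taken with $v+v_*$ and $|u|$ fixed. Choose $\nu'\in(0,2)$ with $\gamma+\nu'\ge2$. The embedding $H^1\subset H^{\nu'/2}$ on the sphere, with Poincaré's inequality, gives
$$\iint\big(\Psi(\sigma)-\Psi(\omega)\big)^2\beta_{\nu'}(\theta)\,d\sigma\,d\omega\le C\int|\nabla_\omega\Psi|^2.$$
So $D(f)$ dominates the form $\mathcal E$ with parameters $(\gamma,\nu')$, and (14) applies. $\square$

**Proof of Corollary 4.** By [ACGM, Theorem 1], an energy-conserving hard-sphere solution satisfies
$$\int f_t\,e^{a\min(t,1)|v|}\,dv\le C\qquad(t\ge0),$$
where $a,C>0$ depend only on the kernel, mass and energy. The $H$-theorem gives $H(f_t)+\int_s^tD(f_\tau)\,d\tau\le H(f_s)\le H_0$ for $s\le t$. Apply Theorem 1 with $(\gamma,\nu,\kappa)=(1,0,1)$, for which (2) is an equality, and then Gronwall's lemma. $\square$

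## 7. Sharpness: proof of Theorem 2

As in [BC], we attach a small, hot tail to a Maxwellian. Let $R\to\infty$ and set
$$L=2aR^\kappa+(\log R)^2\quad(\kappa<2),\qquad L=a'R^2\quad(\kappa=2),$$
where $a<a'<1/2$ in the second case. There is a fixed $\eta>0$ such that $2L\le(1-\eta)R^2$ for large $R$. Define
$$\Phi(x)=\min\{x,\ L\max(1,2x/R^2)\},\qquad f(v)=e^{-\Phi(|v|^2/2)},\qquad \mathcal T=\{|v|^2>2L\}.$$
Then $f\ge e^{-|v|^2/2}$, with equality outside $\mathcal T$. On $\mathcal T$, $f=\exp(-L\max(1,|v|^2/R^2))$.

**Uniform bounds.** For $j>-d$,
$$\int_{\mathcal T}f|v|^j\le C_je^{-L}R^{d+j}.\tag{15}$$
Since $L\ge(\log R)^2$ for large $R$, we also have $f\le C_j\langle v\rangle^{-j}$ for every $j$, uniformly in $R$.

Take $a''$ slightly larger than $a$. From $|v|^\kappa\le R^\kappa\max(1,|v|^2/R^2)$ we get
$$\int_{\mathcal T}fe^{a''|v|^\kappa}\le CR^de^{-(L-a''R^\kappa)}\to0.$$

The mean of $f$ is zero, its mass tends to $(2\pi)^{d/2}$, and its temperature tends to $1$. So $f$ can be normalized by a convergent constant factor and a dilation tending to the identity. The normalized functions satisfy the stated bounds, and their relative entropies tend to $0$ by dominated convergence.

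We may replace $B$ by its homogeneous majorant. Normalization then changes $D/H$ by a bounded factor, so it suffices to estimate this ratio for $f$ itself.

**Entropy.** Let $M_f$ be the Maxwellian with the same mass, mean and temperature as $f$. On the shell $(1-\eta/2)R^2\le|v|^2\le R^2$, we have $f=e^{-L}$ and $\log(f/M_f)\ge\eta R^2/8$ for large $R$. Therefore
$$\int\mathsf e(f,M_f)\ge ce^{-L}R^{d+2}.\tag{16}$$

**Entropy production.** First let $\nu<2$, and put $\Delta=\log(F/F')$. If $F>F'$, then $v$ or $v_*$ lies in $\mathcal T$. By symmetry,
$$D(f)=\frac12\int_{F>F'}BF(1-e^{-\Delta})\Delta\le\int_{v\in\mathcal T}BF\min(\Delta^2,|\Delta|).$$

Let $\tau=|v'_*-v_*|\le\theta|u|$. The function $\Phi$ is nondecreasing and $1$-Lipschitz, so $|\Delta|$ is at most the energy exchanged:
$$|\Delta|\le\tau|v_*|+\tau^2/2.$$
Also $0\le\Phi(x)-2Lx/R^2\le L$, so conservation of energy gives $|\Delta|\le2L$. Treating $\tau\le1$ and $\tau>1$ separately, we find
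$$\min(\Delta^2,|\Delta|)\le C\langle v_*\rangle^2\min(\theta^2|u|^2,L).$$
The hypothesis on $b$ gives $\int b\min(\theta^2|u|^2,L)\,d\sigma\le CL^{1-\nu/2}|u|^\nu$. Hence
$$D(f)\le CL^{1-\nu/2}\int_{\mathcal T}f\int f_*\langle v_*\rangle^2|u|^{\gamma+\nu}\,dv_*\,dv.\tag{17}$$

This also holds for $\nu=2$. Indeed $\Pi v=\Pi v_*$, so
$$|\Pi(\nabla\log f-\nabla\log f_*)|=\big|\Phi'(|v|^2/2)-\Phi'(|v_*|^2/2)\big|\,|\Pi v_*|\le|v_*|,$$
and this quantity vanishes unless $v$ or $v_*$ lies in $\mathcal T$.

Since $\gamma+\nu>-d$ and $f$ decays rapidly, uniformly in $R$, the inner integral in (17) is at most $C|v|^{\gamma+\nu}$ on $\mathcal T$. By (15) and (16),
$$\frac{D(f)}{\int\mathsf e(f,M_f)}\le CR^{\gamma+\nu-2}L^{1-\nu/2}.$$
The right side tends to $0$, because the failure of (2) means $\gamma+\nu-2+\kappa(1-\nu/2)<0$. $\square$

## 8. Upper barriers: proof of Theorem 5

We use two results from [IMS2].

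**Polynomial bounds** (main theorem, parts (1) and (2)). For every $j$, we have $f\le N_j\langle v\rangle^{-j}$. In case (a) this holds for all $t$, and in case (b) it holds for $t\ge t_0/2$. The constant $N_j$ depends only on $j$ and the data in Theorem 5.

**Carleman representation and cancellation lemma** (Section 2.1 there, applied to the kernel restricted to $\theta\le\pi/2$ by symmetrization):
$$Q(f,f)(v)=\int f(w)|v-w|^{\gamma+\nu}\ \mathrm{p.v.}\!\!\int_{\substack{z\perp v-w\\ |z|\le|v-w|}}\frac{f(v+z)-f(v)}{|z|^{d-1+\nu}}\,\tilde b\,dz\,dw+C_Sf(v)\,(f*|\cdot|^\gamma)(v).\tag{18}$$
Here $\tilde b$ depends only on $|z|/|v-w|$ and lies between two positive constants. By the polynomial bound with one fixed exponent, the last term is at most $C\langle v\rangle^\gamma f(v)$.

### The barrier

We choose a large $q\ge32+d$ first, and then a small $\varepsilon\in(0,1)$. In this section $C,c$ are independent of $q$, while $C_q$ may depend on it. None of them depends on $\varepsilon$ or on the integer $n$ introduced below.

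* In case (a), put $\kappa=2$, $t_1=0$ and $a(t)=\varepsilon\le a_0/2$.
* In case (b), put $\kappa=2\gamma/(2-\nu)\le2$, $t_1=t_0/2$ and $a(t)=(\varepsilon\min(t-t_1,1))^{2/(2-\nu)}\le\varepsilon$.

Choose $N=N(q)$ so that $f\le\frac N2\langle v\rangle^{-2q}$ for $t\ge t_1$. In case (a), require also that $f(0)\le\frac N2\langle v\rangle^{-2q}e^{-a_0|v|^2/2}$. For $n\ge1$, set
$$\psi(s)=n\log\Big(1+\frac{a(t)s^{\kappa/2}}n\Big),\qquad \Phi(s)=q\log(1+s)+\psi(s),\qquad G(t,v)=Ne^{-\Phi(|v|^2)}.$$
The function $\psi$ is nondecreasing and concave with $\psi(0)=0$, hence subadditive. The function $\Phi$ is concave and $s\Phi'(s)$ is nondecreasing, so $|\Phi''|\le\Phi'/s$.

We claim that $f<G$ for $t\ge t_1$. Letting $n\to\infty$ then proves (a) and (b).

The claim holds at $t_1$. It also holds for large $|v|$, because $G$ decays only polynomially. If it fails, there is therefore a first contact point $(t,x,v)$. At that point $f(t,x,\cdot)\le G(t,\cdot)$ with equality at $v$, and
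$$Q(f,f)(v)\ge-G(v)\,\partial_t^-\psi(|v|^2),\tag{19}$$
where $\partial_t^-$ is the left derivative.

Put $V=|v|$ and $p=\Phi'(V^2)$. Contact forces $\psi(V^2)\ge\log2$, so $\varepsilon V^\kappa\ge\log2$. Thus $V\to\infty$ as $\varepsilon\to0$, and
$$pV^2\ge q/2,\qquad p\le qV^{-2}+\varepsilon\to0.\tag{20}$$

In (18) we have $z\cdot v=z\cdot w$, so
$$y:=|v+z|^2-V^2=2w\cdot z+|z|^2\ge-|w|^2.\tag{21}$$
We split the first term of (18) into three regions, adapting the decomposition in [IMS2].

### Region 1: $|w|\le V/2$

We have $f(v+z)-f(v)\le G(v)(\chi(y)-1)$, where $\chi(y)=e^{\Phi(V^2)-\Phi(V^2+y)}$.

For $s\ge3V^2/4$, we have $\Phi'(s)\le4p/3$ and $|\Phi''(s)|\le Cp^2$. For $y\ge-|w|^2$, subadditivity gives $\chi(y)\le(4/3)^qe^{\psi(|w|^2)}$. Hence, when $|z|<2|w|$, Taylor's formula yields
$$\chi(y)-1\le-2p\,w\cdot z+C_qp^2|w|^2|z|^2e^{\psi(|w|^2)}.$$
The odd term integrates to zero. Since $f(w)e^{\psi(|w|^2)}\le N\langle w\rangle^{-2q}$, the part $|z|<2|w|$ contributes at most $C_qp^2V^{\gamma+\nu}G(v)$.

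When $|z|\ge2|w|$, we have $y\ge0$, so the integrand is nonpositive. Keep only the collisions with
$$|w|\le\rho_0:=\sqrt{2E_0/m_0},\qquad p^{-1/2}\le|z|\le2p^{-1/2}.$$
They are admissible for small $\varepsilon$, because (20) gives $4\rho_0\le|z|\le V/2\le|v-w|$.

For these collisions $y\ge1/(2p)$. Since $1/(2p)\le V^2$ and $\Phi'(2V^2)\ge p/2$, we get $\chi(y)\le e^{-1/4}$. Also $\int_{B_{\rho_0}}f\ge m_0/2$. Their contribution is therefore at most
$$-c\,p^{\nu/2}V^{\gamma+\nu}G(v).$$

### Region 2: $|w|>V/2$ and $|v+z|\ge V/3$

By (21) and subadditivity, $\psi(|w|^2)+\psi(|v+z|^2)\ge\psi(V^2)$. Therefore
$$f(w)G(v+z)\le C_q\langle w\rangle^{-2q}G(v).\tag{22}$$

For $|z|>1$, discard $-f(v)$ and use (22). For $|z|\le1$, bound the difference by $G(v+z)-G(v)$ and symmetrize in $z$. Then use $|\nabla^2G|\le C_qV^2G$ on $B_1(v)$, together with (22) along the segment $[v-z,v+z]$.

The total contribution is at most
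$$C_qV^2G(v)\int_{|w|>V/2}|w|^{2-2q}\,dw\le C_qV^{\gamma-1}G(v).$$

### Region 3: $|w|>V/2$ and $|v+z|<V/3$

Discard $-f(v)$, and write $v'=v+z$ and $\xi=w-v$. Exchanging the integrations over the orthogonal vectors $z$ and $\xi$ produces the factor $|\xi|/|z|$. So this region contributes at most
$$C\int_{|v'|<V/3}\frac{f(v')}{|z|^{d+\nu}}\int_{\substack{\xi\perp z\\|\xi|\ge|z|}}G(v+\xi)\,|\xi|^{\gamma+\nu+1}\,d\xi\,dv'.$$

Here $|\xi|\ge|z|\ge2V/3\ge2|v'|$, so $|w|^2=V^2+2\xi\cdot v'+|\xi|^2\ge V^2$. In particular $|\xi|\le2|w|$, and
$$G(w)\le G(v)\big(\langle v\rangle/\langle w\rangle\big)^{d+4}\le CG(v)(V/|\xi|)^{d+4}.$$
The inner integral is at most $CV^{d+\gamma+\nu}G(v)$. By the mass bound, this region contributes at most $CV^\gamma G(v)$, with $C$ independent of $q$.

### Conclusion

In case (a), $\partial_t\psi=0$. In case (b), write $a=a(t)$ and $Y=aV^\kappa/(1+aV^\kappa/n)$. Then
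$$Y\le aV^\kappa,\qquad Y\le\frac2\kappa\,pV^2,\qquad \frac{\partial_t^-a}{a}\le C\varepsilon a^{\nu/2-1}.$$
Since $\kappa(1-\nu/2)=\gamma$, it follows that
$$\partial_t^-\psi(V^2)=\frac{\partial_t^-a}{a}\,Y\le C\varepsilon\,Y^{\nu/2}(Y/a)^{1-\nu/2}\le C\varepsilon(pV^2)^{\nu/2}V^\gamma.$$

Insert all these estimates in (19) and divide by $V^\gamma G(v)$:
$$\big(c-C\varepsilon-C_qp^{2-\nu/2}\big)(pV^2)^{\nu/2}\le C+C_q/V.$$
Choose $q$ so that $\frac c2(q/2)^{\nu/2}>C+1$, and then choose $\varepsilon$ small. By (20) this is a contradiction, which proves (a) and (b).

Finally, these pointwise bounds and the hydrodynamic bounds keep the local mass and temperature in compact subsets of $(0,\infty)$, and keep the mean velocity bounded. So $f(t,x,\cdot)$ can be normalized with uniform constants. Theorem 1 applies with $\kappa=2$ when $\gamma\ge0$, and with $\kappa=2\gamma/(2-\nu)$ when $2\gamma+\nu\ge2$. $\square$

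## References

[ACGM] R. Alonso, J. A. Cañizo, I. M. Gamba, C. Mouhot, *A new approach to the creation and propagation of exponential moments in the Boltzmann equation*, Comm. PDE 38 (2013).

[BC] A. V. Bobylev, C. Cercignani, *On the rate of entropy production for the Boltzmann equation*, J. Stat. Phys. 94 (1999).

[BE] G. Bianchi, H. Egnell, *A note on the Sobolev inequality*, J. Funct. Anal. 100 (1991).

[Bo] A. V. Bobylev, *The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules*, Soviet Sci. Rev. C 7 (1988).

[C] C. Cercignani, *H-theorem and trend to equilibrium in the kinetic theory of gases*, Arch. Mech. 34 (1982).

[CC] E. Carlen, M. Carvalho, *Strict entropy production bounds and stability of the rate of convergence to equilibrium for the Boltzmann equation*, J. Stat. Phys. 67 (1992).

[CSS] S. Cameron, L. Silvestre, S. Snelson, *Global a priori estimates for the inhomogeneous Landau equation with moderately soft potentials*, Ann. Inst. H. Poincaré C 35 (2018).

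[DEFFL] J. Dolbeault, M. Esteban, A. Figalli, R. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, arXiv:2209.08651.

[DMV] L. Desvillettes, C. Mouhot, C. Villani, *Celebrating Cercignani's conjecture for the Boltzmann equation*, Kinet. Relat. Models 4 (2011), arXiv:1009.4006.

[DV] L. Desvillettes, C. Villani, *On the spatially homogeneous Landau equation for hard potentials II*, Comm. PDE 25 (2000).

[Fo] N. Fournier, *On exponential moments of the homogeneous Boltzmann equation for hard potentials without cutoff*, arXiv:2012.02982.

[GPV] I. M. Gamba, V. Panferov, C. Villani, *Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation*, Arch. Ration. Mech. Anal. 194 (2009).

[IMS1] C. Imbert, C. Mouhot, L. Silvestre, *Gaussian lower bounds for the Boltzmann equation without cut-off*, SIAM J. Math. Anal. 52 (2020), arXiv:1903.11278.

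[IMS2] C. Imbert, C. Mouhot, L. Silvestre, *Decay estimates for large velocities in the Boltzmann equation without cutoff*, J. Éc. polytech. Math. 7 (2020), arXiv:1804.06135.

[L] D. Lee, *Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations*, arXiv:2611.23902.

[M] C. Mouhot, *Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials*, Comm. Math. Phys. 261 (2006).

[TV] G. Toscani, C. Villani, *Sharp entropy dissipation bounds and explicit rate of trend to equilibrium for the spatially homogeneous Boltzmann equation*, Comm. Math. Phys. 203 (1999).

[V1] C. Villani, *A review of mathematical topics in collisional kinetic theory*, Handbook of Mathematical Fluid Dynamics I (2002).

[V2] C. Villani, *Cercignani's conjecture is sometimes true and always almost true*, Comm. Math. Phys. 234 (2003).

[W] B. Wennberg, *Entropy dissipation and moment production for the Boltzmann equation*, J. Stat. Phys. 86 (1997).
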